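\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{coroll}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{rk}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Indivisibility at prime conductor]{Indivisibility of twisted $L$-values
and Heegner points of prime conductor}
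\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$. We show that, as $p\to\infty$,
asymptotically at least half of the twists of $E$ by powers of the
Teichm\"uller character have a central $L$-value whose algebraic part is a
$p$-adic unit. For ordinary $p$, the corresponding branches of the $p$-adic
$L$-function are therefore invertible. For almost all $p$ we obtain the same
proportion for the $p$-indivisibility of Heegner points of conductor $p$.
\end{abstract}

\maketitle

\section{Introduction}

Kummer proved that an odd prime $p$ divides the class number of $\Q(\mu_p)$
exactly when it divides one of the Bernoulli numbers $B_2,B_4,\dots,B_{p-3}$.
One expects very few of these to be divisible by $p$. Carlitz \cite{Car}
bounded the relative class number by estimating a determinant, and his bound
implies that asymptotically at least half of them are prime to $p$. As far as
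we know, this proportion has not been improved.

For an elliptic curve the role of the Bernoulli numbers is played by twisted
central $L$-values, or by Heegner points when the root number forces these
values to vanish. The problem we address is whether a positive proportion of
them are non-zero modulo a prime $\ell$, when the twist runs through the
characters of a large prime conductor $q$. We show that this is so as soon as
$\ell>q^{1/2+\varepsilon}$ and $\ell$ does not divide the number of characters.
For Dirichlet twists this holds for all large $q$, and for Heegner points it
holds for almost all $q$. The range includes $\ell=q$, which is the case
relevant to Iwasawa theory.

Let $E/\Q$ have conductor $N$ and real and imaginary N\'eron periods
$\Omega^+$, $\Omega^-$. For a non-trivial character $\chi$ modulo an odd prime
$q\nmid N$, with Gauss sum $g(\chi)$ and $\chi(-1)=\pm1$, put
\[
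 \theta(\chi)=\frac{g(\chi)L(E,\overline\chi,1)}{\Omega^\pm}.
\]
There is an integer $d_E\ge1$ such that $d_E\theta(\chi)$ is always an
algebraic integer. We view it in $\overline\Q_\ell$ through a fixed embedding.

\begin{thm}\label{thm:cyc}
There is a constant $C=C(E)$ with the following property. Let $q\nmid 2N$ and
$\ell\nmid d_E(q-1)$ be primes. For either parity, the number of non-trivial
characters $\chi$ modulo $q$ of that parity for which $\theta(\chi)$ is an
$\ell$-adic unit is at least
\[
 \frac{q-1}2\Big(1-\frac{\log q+2\log\log q+C}{2\log\ell}\Big)-Cq^{9/10}.
\]
\end{thm}

Take $\ell=q=p$, so that the $\chi$ are the powers of the Teichm\"uller
character $\omega$.

\begin{coroll}\label{cor:branches}
Suppose that $p$ is a large prime of good ordinary reduction for $E$. For at
least
\[
 \frac p2-O_E\Big(\frac{p\log\log p}{\log p}\Big)
\]
classes $j$ modulo $p-1$, the branch $L_p(E,\omega^j,T)$ of the $p$-adic
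$L$-function is a unit of $\Z_p[[T]]$; that is, both of its Iwasawa invariants
vanish. If $E$ has no complex multiplication, then for these $j$ the
$\omega^j$-component of $\Sel_{p^\infty}(E/\Q(\mu_{p^n}))$ is zero for every
$n\ge1$.
\end{coroll}

To state the result in rank one, fix an imaginary quadratic field $K$ of
discriminant $-D<-4$ in which every prime dividing $N$ splits, and let $\eta$
be its quadratic character. For a prime $q\nmid 2ND$ let $H_q$ be the ring
class field of conductor $q$, let $G_q=\Gal(H_q/K)$, and let $P_q\in E(H_q)$ be
a Heegner point of conductor $q$ for a fixed modular parametrisation. For a
character $\chi$ of $G_q$ put
\[
 P_\chi=\sum_{\sigma\in G_q}\chi(\sigma)^{-1}P_q^\sigma .
\]
Let $\nu_q$ be the number of $\chi$ with $P_\chi\ne0$ in $E(H_q)\otimes\C$. If
$\ell\nmid\#G_q$, we call $P_\chi$ \emph{$\ell$-indivisible} when its image in
$(E(H_q)/\mathrm{torsion})\otimes\overline{\mathbb F}_\ell$ is non-zero.

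\begin{thm}\label{thm:heegner}
There is a constant $C$, depending only on $E$, $K$ and the parametrisation,
such that the following hold for all primes $q\nmid 2ND$.
\begin{enumerate}
\item[(i)] For every prime $\ell\nmid\#G_q$, the number of $\chi$ for which
$P_\chi$ is $\ell$-indivisible is at least
\[
 \nu_q\Big(1-\frac{\log q+\log\log q+C}{2\log\ell}\Big).
\]
\item[(ii)] If $q-\eta(q)$ has at most $1.08\log\log q$ distinct prime factors,
then $\nu_q\ge(1-C(\log q)^{-1/50})\,\#G_q$.
\end{enumerate}
In particular, as $p\to\infty$ in a set of primes of density one, $P_\chi$ is
$p$-indivisible for at least $(\frac12-o(1))\,\#G_p$ characters $\chi$ of $G_p$.
\end{thm}

Most earlier work on non-vanishing modulo $\ell$ keeps $\ell$ fixed. Under
suitable hypotheses, Stevens \cite{Ste} and Ash--Ginzburg \cite{AG} produce
Dirichlet twists that are non-zero modulo $\ell$, and Lee--Sun \cite{LS} obtain
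$\gg X$ of them among the $\asymp X^2$ characters of modulus at most $X$.
Cornut \cite{Cor} and Vatsal \cite{Vat} treat Heegner points whose conductor is
a growing power of a fixed prime, while Burungale--Hida--Tian \cite{BHT} let the
field $K$ vary. We are not aware of an earlier result giving a positive
proportion in either of the two families above.

Bounding a $p$-adic valuation by an archimedean estimate is an old idea, and in
rank zero our argument is an adaptation of Carlitz's. For elliptic curves with
complex multiplication the idea was used by Coates--Liang--Sujatha \cite{CLS}.
Chakravarthy \cite{Cha} combined the size of modular symbols with a
non-vanishing theorem of Chinta to prove that $\mu\le1$ on the trivial branch
for large $p$, and we use the same two ingredients. His approach to
Greenberg's conjecture was taken further by Geng--Zhai \cite{GZ} and in
\cite{New}, which also give upper bounds for $\lambda$. The latter paper takes
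norms from a coefficient field, and so obtains bounds on average over a Galois
orbit. That is the mechanism behind thm.~\ref{thm:cyc} as well. What is
specific here is its application to the tame characters themselves, where it
yields units and hence $\lambda=0$ on a positive proportion of the branches.

In rank one there is no algebraic integer whose norm could be taken. We bound
instead the index of the lattice of Heegner points in its saturation. The
conjugates of $P_q$ have height $O(\log q)$, whereas a theorem of
Baker--Silverman prevents the saturation from containing short vectors.
Minkowski's theorem then gives part (i) of thm.~\ref{thm:heegner}. Part (ii) is
an auxiliary statement in characteristic zero. It is proved by a first moment
computation of the kind found in \cite{RV} and \cite{Tem}, averaged over a
Galois orbit as in Rohrlich's work \cite{Roh}, with the off-diagonal terms
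estimated by a sieve in the manner of Holowinsky \cite{Hol}.

The results have clear limitations. The expected proportion for $\ell=q$ is
one, and we do not get beyond one half. The theorems say nothing when
$\ell<q^{1/2}$, so the problem for fixed $\ell$ remains open. The method also
fails in higher weight, where the modular symbols are too large.

Section~\ref{sec:lattices} contains the lattice estimate common to both
theorems. We apply it to modular symbols in section~\ref{sec:cyc} and to
Heegner points in section~\ref{sec:heegner}. The non-vanishing statement,
thm.~\ref{thm:heegner}(ii), occupies section~\ref{sec:nonvan}.

\section{Notation}

The letters $p$, $q$, $\ell$, $r$ denote primes. We fix embeddings of
$\overline\Q$ into $\C$ and into $\overline\Q_\ell$, and normalise the
valuation by $\ord_\ell(\ell)=1$. We write $\tau(n)$ for the number of divisors
of $n$, $t(n)$ for the number of its distinct prime factors, and $\varphi$ for
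Euler's function.

Let $f=\sum a_ne^{2\pi inz}$ be the newform attached to $E$ and put
$\lambda(n)=a_n/\sqrt n$, so that $|\lambda(n)|\le\tau(n)$. A superscript
$(M)$ on an $L$-function means that the Euler factors at primes dividing $M$
are omitted.

Implied constants may depend on $E$, $K$, the modular parametrisation and a
small $\varepsilon>0$. They never depend on $q$ or $\ell$.

\section{Divisibility in lattices with a group action}\label{sec:lattices}

Let $G$ be a finite abelian group and $M$ a $\Z[G]$-module that is free of
finite rank over $\Z$. Suppose that $M\otimes\R$ carries a $G$-invariant
Euclidean norm. The covolume of a subgroup of $M$ is always taken inside its
real span.

Suppose that $\ell\nmid\#G$. The ring $\OO=\Z_\ell[\mu_{\#G}]$ is then
unramified over $\Z_\ell$, and $\OO[G]$ contains the idempotent $e_\chi$ of each
character $\chi$ of $G$.

\begin{df}
For $z\in M$ let $\mathcal X(z)$ be the set of $\chi$ with $e_\chi z\ne0$. For
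$\chi\in\mathcal X(z)$ let $v(z,\chi)$ be the largest integer $n$ such that
$e_\chi z\in\ell^n(M\otimes\OO)$.
\end{df}

\begin{prop}\label{prop:lattice}
Suppose that $z\in M$ is non-zero, and put $\nu=\#\mathcal X(z)$.
\begin{enumerate}
\item[(i)] If the inner product takes integer values on $M$, then
\[
 \sum_{\chi\in\mathcal X(z)}v(z,\chi)\le\nu\,\frac{\log|z|^2}{2\log\ell}.
\]
\item[(ii)] If $|z'|^2\ge c>0$ for all non-zero $z'\in M$, then
\[
 \sum_{\chi\in\mathcal X(z)}v(z,\chi)\le\nu\,\frac{\log(\nu|z|^2/c)}{2\log\ell}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $M_0=\Z[G]z$ and let $M_1=M\cap\Q M_0$ be its saturation. We have
\[
 M_0\otimes\OO=\bigoplus_{\chi\in\mathcal X(z)}\OO\,e_\chi z ,
\]
so both lattices have rank $\nu$. As $M/M_1$ is torsion-free, each
$e_\chi(M_1\otimes\OO)$ with $\chi\in\mathcal X(z)$ is a direct summand of rank
one of $M\otimes\OO$. Thus $e_\chi z$ is $\ell^{v(z,\chi)}$ times a generator
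of this summand. Since $\OO$ is unramified, it follows that
\begin{equation}\label{eq:index}
 \sum_{\chi\in\mathcal X(z)}v(z,\chi)=\ord_\ell\,[M_1:M_0]
 \le\frac1{\log\ell}\log\frac{\covol M_0}{\covol M_1}.
\end{equation}

Choose $\nu$ linearly independent translates $\sigma z$. They span a subgroup
of finite index in $M_0$ and all have length $|z|$. Hadamard's inequality gives
$\covol M_0\le|z|^\nu$.

In case (i) the Gram determinant of $M_1$ is a positive integer, so
$\covol M_1\ge1$. In case (ii) an open cube of side $2\sqrt{c/\nu}$ centred at
the origin of $M_1\otimes\R$ contains no non-zero point of $M_1$. Hence
$\covol M_1\ge(c/\nu)^{\nu/2}$ by Minkowski's theorem. Both claims now follow
from \eqref{eq:index}.
\end{proof}

\begin{rk}\label{rk:count}
The $v(z,\chi)$ are non-negative integers. The right-hand sides in the
proposition therefore also bound the number of $\chi\in\mathcal X(z)$ with
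$v(z,\chi)>0$.
\end{rk}

\section{Twists by Dirichlet characters}\label{sec:cyc}

\subsection{Modular symbols}

For $x\in\Q$ define real numbers $[x]^\pm$ by
\[
 2\pi i\int_{i\infty}^xf(z)\,dz=[x]^+\Omega^++[x]^-\Omega^- .
\]
They depend only on $x$ modulo $1$, and $[-x]^\pm=\pm[x]^\pm$. By the
Manin--Drinfeld theorem they are rational with a common denominator, which we
take as $d_E$. Birch's formula \cite[\S I.8]{MTT} states that
\begin{equation}\label{eq:birch}
 \theta(\chi)=\sum_{a=1}^{q-1}\chi(a)[a/q]^\pm
 \qquad(\chi\ne1,\ \chi(-1)=\pm1).
\end{equation}

We also have
\begin{equation}\label{eq:size}
 [a/q]^\pm\ll\log q .
\end{equation}
Indeed, following Manin \cite{Man}, the convergents of $a/q$ break the path
from $i\infty$ to $a/q$ into $O(\log q)$ translates of the imaginary axis by
elements of $\mathrm{SL}_2(\Z)$. The integral of $f(z)\,dz$ along such a
translate depends only on a coset of $\Gamma_0(N)$, so it takes finitely many
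values.

In characteristic zero we use the following result.

\begin{thm}[{Chinta \cite[Thm.~1]{Chi}}]\label{thm:chinta}
For $q$ prime, the order of vanishing of $L(E/\Q(\mu_q),s)$ at $s=1$ is
$O(q^{7/8+\varepsilon})$. In particular, $L(E,\chi,1)=0$ for only
$O(q^{7/8+\varepsilon})$ characters $\chi$ modulo $q$.
\end{thm}

\begin{proof}[Proof of thm.~\ref{thm:cyc}]
By increasing $C$ we may assume that $q$ is large. Let $G=(\Z/q)^\times$, with
elements written $\sigma_a$, and give $M=\Z[G]$ the inner product for which the
$\sigma_a$ are orthonormal. Fix a sign and put
\[
 z=d_E\sum_{a=1}^{q-1}[a/q]^\pm\sigma_a\in M .
\]
By \eqref{eq:size}, $|z|^2\ll q(\log q)^2$.

If $\chi$ has the opposite parity, then $e_\chi z=0$. If $\chi\ne1$ has the
chosen parity, then $e_\chi z=d_E\theta(\chi)e_\chi$ by \eqref{eq:birch}. Since
$M\otimes\OO=\bigoplus\OO e_\chi$ and $\ell\nmid d_E$, we get
$v(z,\chi)=\ord_\ell\theta(\chi)$ whenever $\theta(\chi)\ne0$. By
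thm.~\ref{thm:chinta},
\[
 \frac{q-1}2-O(q^{9/10})\le\#\mathcal X(z)\le\frac{q-1}2 .
\]
Prop.~\ref{prop:lattice}(i) gives
\[
 \sum_{\chi\in\mathcal X(z)}v(z,\chi)\le
 \frac{q-1}2\cdot\frac{\log q+2\log\log q+O(1)}{2\log\ell},
\]
and we conclude by rk.~\ref{rk:count}.
\end{proof}

\subsection{Branches and Selmer groups}

Suppose that $p\nmid 2d_E$ is a prime of good ordinary reduction, and let
$\alpha\in\Z_p^\times$ be the unit root of $X^2-a_pX+p$. The branch
$L_p(E,\omega^j,T)$ lies in $\Z_p[[T]]$, and for $j\not\equiv0\pmod{p-1}$ its
constant term is $\alpha^{-1}\theta(\omega^j)$ \cite[\S\S I.10--14]{MTT}. By the
functional equation, $\theta(\omega^j)$ and $\theta(\omega^{-j})$ differ by a
root of unity. The set of $j$ with invertible branch is thus stable under
$j\mapsto-j$, so sign conventions for eigenspaces will not matter.

Let $\mathfrak X$ be the Pontryagin dual of
$\Sel_{p^\infty}(E/\Q(\mu_{p^\infty}))$. We need two facts about it.
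\begin{enumerate}
\item[(a)] (Kato \cite[Thm.~17.4]{Kat}.) The module $\mathfrak X$ is torsion
over $\Z_p[[T]]$. If the Galois representation on $T_pE$ has image
$\mathrm{GL}_2(\Z_p)$, then the characteristic ideal of each
$\Gal(\Q(\mu_p)/\Q)$-eigenspace of $\mathfrak X$ divides the corresponding
branch of the $p$-adic $L$-function.
\item[(b)] (Greenberg \cite[Prop.~4.14]{Gre}, applied over $\Q(\mu_p)$.) If
$\mathfrak X$ is torsion and $E(\Q(\mu_p))[p]=0$, then $\mathfrak X$ has no
non-zero finite $\Z_p[[T]]$-submodule.
\end{enumerate}
The periods in (a) agree with $\Omega^\pm$ up to $p$-adic units when $p$ is
large.

\begin{proof}[Proof of cor.~\ref{cor:branches}]
A power series is invertible exactly when its constant term is. The first
assertion is therefore thm.~\ref{thm:cyc} with $\ell=q=p$, summed over both
parities.

Suppose that $E$ has no complex multiplication. For large $p$ the
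representation on $T_pE$ is surjective \cite{Ser}. In particular
$E(\Q(\mu_{p^\infty}))[p]=0$. If the branch at $j$ is invertible, the
corresponding eigenspace of $\mathfrak X$ is finite by (a), and hence zero by
(b). The absence of $p$-torsion also shows, by inflation--restriction, that the
Selmer group over $\Q(\mu_{p^n})$ injects into the one over
$\Q(\mu_{p^\infty})$.
\end{proof}

\section{Heegner points}\label{sec:heegner}

Let $\OO_q=\Z+q\OO_K$, and identify $G_q$ with $\Pic(\OO_q)$. The kernel of
$G_q\to\Pic(\OO_K)$ is $(\OO_K/q)^\times/(\Z/q)^\times$, which is cyclic of
order $q-\eta(q)$. Thus $\#G_q=h(q-\eta(q))$, where $h$ is the class number of
$K$.

Fix an ideal $\mathfrak n$ with $\OO_K/\mathfrak n\cong\Z/N$, and a
parametrisation $\pi:X_0(N)\to E$ that sends $\infty$ to $0$. Then
$P_q=\pi(x_q)$, where $x_q\in X_0(N)(H_q)$ corresponds to the isogeny
$\C/\OO_q\to\C/(\mathfrak n\cap\OO_q)^{-1}$. We write $\hat h$ for the absolute
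N\'eron--Tate height on $E$.

\begin{lm}\label{lm:height}
We have $\hat h(P_q)\ll\log q$.
\end{lm}

\begin{proof}
The curve $\C/\OO_q$ is related to $\C/\OO_K$ by an isogeny of degree $q$, so
its stable Faltings height is at most $\frac12\log q+O(1)$. Comparing the
Faltings height with the Weil height of the $j$-invariant
\cite[Prop.~2.1]{Sil}, we see that $j(x_q)$ has height $O(\log q)$. The height
of $j(x)$ is a height on $X_0(N)$ attached to an ample divisor. It therefore
dominates $\hat h(\pi(x))$, up to multiplicative and additive constants.
\end{proof}

\begin{thm}[{Baker--Silverman \cite{BS}}]\label{thm:bs}
There is a constant $c=c(E,K)>0$ such that $\hat h(P)\ge c$ for every
non-torsion point $P$ of $E$ defined over an abelian extension of $K$.
\end{thm}

\begin{proof}[Proof of thm.~\ref{thm:heegner}\textup{(i)}]
We may assume that $\nu_q>0$. Let $M=E(H_q)/\mathrm{torsion}$, with the norm
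$\hat h^{1/2}$, and let $z$ be the image of $P_q$. Then $P_\chi$ maps to
$\#G_q\cdot e_\chi z$. So $\#\mathcal X(z)=\nu_q$, and $P_\chi$ is
$\ell$-indivisible if and only if $\chi\in\mathcal X(z)$ and $v(z,\chi)=0$.

As $H_q/K$ is abelian, thm.~\ref{thm:bs} shows that
prop.~\ref{prop:lattice}(ii) applies with a constant $c$ independent of $q$. By
lemma~\ref{lm:height} and the bound $\nu_q\le h(q+1)$, we have
$\nu_q|z|^2/c\ll q\log q$. The result follows from rk.~\ref{rk:count}.
\end{proof}

\begin{rk}
The exponent $\frac12$ has different origins in the two theorems. For modular
symbols it comes from the length of the generator. For Heegner points the
generator is short, and it comes from the dimension in Minkowski's theorem.
\end{rk}

\section{Non-vanishing of Heegner points in characteristic zero}
\label{sec:nonvan}

Throughout this section $q$ is large, $G=G_q$, and $\mathcal L=\log q$. We will
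deduce thm.~\ref{thm:heegner}(ii) from the following criterion.

\begin{prop}\label{prop:criterion}
Suppose that $\chi$ is a character of $G$ of order $m$ whose kernel has order
$k$. If $k\le\mathcal L^{1/20}$ and $2^{t(m)}\le\mathcal L^{3/4}$, then
$P_\chi\ne0$ in $E(H_q)\otimes\C$.
\end{prop}

\subsection{A formula for the central derivative}

Suppose that $\chi$ is primitive, meaning that it does not factor through
$\Pic(\OO_K)$. The $L$-function of $E/K$ twisted by $\chi$, normalised to have
centre $\frac12$, is
\[
 L(s,\chi)=L^{(Nq)}(2s,\eta)\sum_{(\fa,q)=1}
 \frac{\chi(\fa)\lambda(\Nm\fa)}{\Nm\fa^{s}},
\]
where $\fa$ runs through integral ideals of $\OO_K$. Put $Q=NDq^2/4\pi^2$. The
function $\Lambda(s)=Q^s\Gamma(s+\frac12)^2L(s,\chi)$ is entire and satisfies
$\Lambda(s)=-\Lambda(1-s)$. The Gross--Zagier formula for ring class characters
\cite[Thm.~1.1]{CST} expresses $L'(\frac12,\chi)$ as a non-zero multiple of the
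height of $P_\chi$. Hence
\begin{equation}\label{eq:gz}
 L'(\tfrac12,\chi)\ne0\iff P_\chi\ne0 .
\end{equation}

Integrate $\Lambda(\frac12+s)s^{-2}$ along $\re s=2$, move the contour to
$\re s=-2$, and apply the functional equation. This gives
\begin{equation}\label{eq:afe}
 L'(\tfrac12,\chi)=2\sum_{\sigma\in G}\chi(\sigma)S(\sigma),\qquad
 S(\sigma)=\sum_{\substack{\fa\in\sigma\\(\fa,q)=1}}
 \frac{\lambda(\Nm\fa)}{\sqrt{\Nm\fa}}\,V\Big(\frac{\Nm\fa}Q\Big),
\end{equation}
where
\[
 V(u)=\frac1{2\pi i}\int_{\re s=2}L^{(Nq)}(1+2s,\eta)\,\Gamma(1+s)^2u^{-s}
 \frac{ds}{s^2}.
\]
Moving this contour to the left when $u\le1$, we find that, uniformly in $q$,
\begin{equation}\label{eq:V}
 V(u)\ll(1+u)^{-2}\log(2+u^{-1}).
\end{equation}

Let $F(x,y)=Ax^2+Bxy+Cy^2$ be the reduced primitive form of discriminant
$-Dq^2$ attached to $\sigma$; see \cite[\S7]{Cox}. Its first coefficient
$A=A_\sigma$ satisfies $|B|\le A\le q\sqrt{D/3}$. It is prime to $q$: otherwise
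$q\mid B$ and $q\nmid C$, which would force $q^2\mid A$. The ideals
$\fa\in\sigma$ prime to $q$ correspond to the pairs $\pm(x,y)$ with
$q\nmid F(x,y)$, and $\Nm\fa=F(x,y)$. In particular $A_\sigma$ is the least norm
of such an ideal. Since $\OO_K$ has $O(u)$ ideals of norm at most $u$,
\begin{equation}\label{eq:few}
 \#\{\sigma:A_\sigma\le u\}\ll u .
\end{equation}
Write $S(\sigma)=S_0(\sigma)+S_1(\sigma)$, where $S_0$ collects the terms with
$y=0$ and $S_1$ those with $y\ge1$.

\subsection{The terms with $y=0$}

\begin{lm}\label{lm:line}
We have $S_0(\sigma)\ll A_\sigma^{-1/2+\varepsilon}\mathcal L$. Moreover there
is a number $c_q$, with $|c_q|\gg1$, such that
\[
 S_0(\sigma)=c_q\log Q\prod_{r\mid A_\sigma}\frac{a_r}{r+1}+O(1)
\]
whenever $A_\sigma$ is a squarefree divisor of $D$.
\end{lm}

\begin{proof}
Let $Z(w)=\sum_{x\ge1,\,q\nmid x}\lambda(x^2)x^{-w}$. Up to Euler factors at the
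primes dividing $Nq$, it equals $L(w,\Sym^2f)/\zeta(2w)$. By \cite{Shi} it is
holomorphic and of polynomial growth in $\re w\ge\frac34$, uniformly in $q$.
Also $|Z(1)|\gg1$, because $L(1,\Sym^2f)\ne0$.

For $r\nmid N$ and $e\ge1$ the Hecke relations give
\[
 \sum_{j\ge0}\lambda(r^{e+2j})X^j=
 \frac{\lambda(r^e)-\lambda(r^{e-2})X}{1+X}\sum_{j\ge0}\lambda(r^{2j})X^j,
\]
where $\lambda(r^{-1})=0$. For $r\mid N$ the same identity holds with the
fraction replaced by $\lambda(r)^e$. Therefore
\[
 \sum_{x\ge1,\,q\nmid x}\lambda(Ax^2)x^{-w}=g_A(w)Z(w),
\]
where $g_A(w)$ is the product of these factors over $r^e\,\|\,A$, evaluated at
$X=r^{-w}$. It is holomorphic and $O(A^\varepsilon)$ in $\re w\ge\frac34$. Now
\[
 S_0(\sigma)=\frac{A^{-1/2}}{2\pi i}\int_{\re s=2}
 (g_AZ)(1+2s)\,L^{(Nq)}(1+2s,\eta)\,\Gamma(1+s)^2\Big(\frac QA\Big)^s
 \frac{ds}{s^2}.
\]
Move the contour to $\re s=-\frac18$. Since $A\le Q$, we obtain
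\[
 S_0(\sigma)=c_qA^{-1/2}g_A(1)\log(Q/A)+O(A^{-1/2+\varepsilon}),
\]
with $c_q=Z(1)L^{(Nq)}(1,\eta)$. Both assertions follow, as
$r^{-1/2}g_r(1)=a_r/(r+1)$ for $r\nmid N$.
\end{proof}

\subsection{The remaining terms}

We will not need any cancellation here. The following is a special case of
Henriot's uniform version of the Nair--Tenenbaum bound; see \cite{Hen}, Thm.~5
and its corollaries, together with the erratum.

\begin{thm}[Henriot]\label{thm:henriot}
For each $\delta>0$ there is a constant $\kappa$ with the following property.
Let $U\in\Z[x]$ be a primitive irreducible quadratic polynomial, and let
$\Delta$ be twice the product of its leading coefficient and its discriminant.
Let $\rho(r)$ be the number of its roots modulo $r$, and $\|U\|$ the sum of the
absolute values of its coefficients. If $\Phi$ is multiplicative,
$0\le\Phi\le\tau$, and $X\ge\kappa\|U\|^\delta$, then
\[
 \sum_{X<x\le2X}\Phi(|U(x)|)\le\kappa X\prod_{r\mid\Delta}
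 \Big(1+\frac1r\Big)^{\kappa}
 \exp\Big(\sum_{r\le X,\ r\nmid\Delta}\frac{\rho(r)(\Phi(r)-1)}r\Big).
\]
\end{thm}

\begin{lm}\label{lm:offline}
Uniformly in $\sigma$, we have $S_1(\sigma)\ll(\log\mathcal L)^{O(1)}$.
\end{lm}

\begin{proof}
For $R\ge1$ let $\Sigma(R)$ be the sum of $|\lambda(F(x,y))|$ over all pairs
with $y\ge1$ and $F(x,y)\le R^2$. Put
\[
 X=\frac R{\sqrt A},\qquad Y=\frac{2R\sqrt A}{q\sqrt D},
\]
so that $XY\ll R^2/q$ and $Y\le2X/\sqrt3$. The identity
\[
 F(x,y)=A\Big(x+\frac{By}{2A}\Big)^2+\frac{Dq^2y^2}{4A}
\]
shows that these pairs satisfy $1\le y\le Y$ and $|x|\le X+Y/2\le2X$. If there
is such a pair at all, then $Y\ge1$ and $X\gg1$. The number of pairs is thus
$O(R^2/q)$, and the divisor bound gives
\begin{equation}\label{eq:trivial}
 \Sigma(R)\ll R^{2+\varepsilon}/q .
\end{equation}

\medskip
\emph{Claim:} If $q^{9/10}\le R\le q^2$, then
$\Sigma(R)\ll(\log\mathcal L)^{O(1)}R^2/q$.
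\medskip

In this range $X\gg q^{2/5}$. Fix $y$ with $1\le y\le Y$ and write
$F(x,y)=g\,U(x)$, with $g\ge1$ an integer and $U\in\Z[x]$ primitive. Then $g$
divides $\gcd(A,y^2)$, because $F$ is primitive. Also $\|U\|\ll q^6$, and $U$
has splitting field $K$.

Define a multiplicative function $\Phi$ by $\Phi(r^e)=e+1$ for $r\mid A$ and
$\Phi(r^e)=|\lambda(r^e)|$ otherwise. Then
$|\lambda(gn)|\le\tau(g)\Phi(n)$ for all $n\ge1$. For $r\nmid 2ADqy$ we have
$r\nmid\Delta$, $\rho(r)=1+\eta(r)$ and $\Phi(r)=|\lambda(r)|$. The other
primes divide an integer of size $q^{O(1)}$, so they affect the bound in
thm.~\ref{thm:henriot} by a factor $(\log\mathcal L)^{O(1)}$ at most.

For $r\nmid N$ we have
$|\lambda(r)|-1\le\frac12(\lambda(r)^2-1)=\frac12\lambda(r^2)$. So for $u\ge2$
and $s=1+1/\log u$,
\[
 \sum_{r\le u}\frac{(1+\eta(r))(|\lambda(r)|-1)}r
 \le\frac12\log\big(L(s,\Sym^2f)L(s,\Sym^2f\otimes\eta)\big)+O(1).
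\]
The right-hand side is bounded above. Indeed $f\otimes\eta\ne f$, as $D$ is
prime to $N$, so neither $L$-function has a pole at $s=1$.

Use the divisor bound for $|x|\le X^{1/2}$, and apply thm.~\ref{thm:henriot} to
$U(\pm x)$ on dyadic intervals in the remaining range. We get
\[
 \sum_{|x|\le2X}|\lambda(F(x,y))|\ll
 \tau(\gcd(A,y^2))\,X(\log\mathcal L)^{O(1)}.
\]
Finally, $r^e\mid y^2$ means that $r^{\lceil e/2\rceil}\mid y$, and so
\[
 \sum_{y\le Y}\tau(\gcd(A,y^2))\le Y\prod_{r\mid A}\Big(1+\frac2{r-1}\Big)
 \ll Y(\log\mathcal L)^2 .
\]
This proves the claim.

\medskip

By \eqref{eq:V},
\[
 S_1(\sigma)\ll\sum_{R=2^i}\frac{\Sigma(R)}R
 \Big(1+\frac Rq\Big)^{-4}\log\Big(2+\frac qR\Big).
\]
The terms with $R<q^{9/10}$ or $R>q^2$ contribute $O(1)$, by
\eqref{eq:trivial}. The others contribute $(\log\mathcal L)^{O(1)}$, by the
claim.
\end{proof}

\subsection{Averaging over a Galois orbit}

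As in \cite{Cor} and \cite{Vat}, the classes of ramified ideals have to be
treated separately. Let $G_0\subseteq G$ consist of the classes of the
squarefree products $\mathfrak d$ of ramified primes of $K$. These classes have
order at most two.

For large $q$ the class $\sigma$ of $\mathfrak d$ has
$A_\sigma=\Nm\mathfrak d$. To see this, note that $F(x,y)\gg q$ when $y\ne0$.
So $\Nm\mathfrak d=A_\sigma x^2$, and $\Nm\mathfrak d$ is squarefree. In
particular distinct $\mathfrak d$ have distinct classes.

\begin{lm}\label{lm:order}
If $\sigma\notin G_0$ has order $n$, then $A_\sigma^n\ge q$.
\end{lm}

\begin{proof}
Let $\fa\in\sigma$ have norm $A_\sigma$, and write $\fa^n=\beta\OO_K$ with
$\beta\in\OO_q$. By minimality of its norm, $\fa$ is not divisible by any
rational prime. If $\beta\in\Z$, then $\fa=\overline\fa$, so that
$\sigma\in G_0$. Hence $\beta\notin\Z$, and
$A_\sigma^n=\Nm\beta\ge Dq^2/4\ge q$.
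\end{proof}

\begin{proof}[Proof of prop.~\ref{prop:criterion}]
The Galois conjugates of $\chi$ are the $\chi^j$ with $j\in(\Z/m)^\times$. They
are primitive, since $k<q-\eta(q)$. Put
\[
 w(\sigma)=\frac1{\varphi(m)}\sum_{j\in(\Z/m)^\times}\chi(\sigma)^j .
\]
Suppose that $\chi(\sigma)$ has order $d$. Then $|w(\sigma)|=1/\varphi(d)$ if
$d$ is squarefree, and $w(\sigma)=0$ otherwise. Each $d\mid m$ occurs for
$k\varphi(d)$ elements $\sigma$, so
\begin{equation}\label{eq:l1}
 \sum_{\sigma\in G}|w(\sigma)|=k\,2^{t(m)}\le\mathcal L^{4/5}.
\end{equation}
By \eqref{eq:afe}, the average of $L'(\frac12,\chi^j)$ over $j$ equals
$2\sum_\sigma w(\sigma)S(\sigma)$. We split this sum into three parts.

First, lemma~\ref{lm:offline} and \eqref{eq:l1} show that
$\sum_\sigma w(\sigma)S_1(\sigma)=o(\mathcal L)$.

Second, for $\sigma\in G_0$ we have $w(\sigma)=\chi(\sigma)=\pm1$. Writing
$\mathfrak r$ for the prime of $K$ above $r\mid D$, lemma~\ref{lm:line} gives
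\[
 \sum_{\sigma\in G_0}w(\sigma)S_0(\sigma)=
 c_q\log Q\prod_{r\mid D}\Big(1+\frac{\chi(\mathfrak r)a_r}{r+1}\Big)+O(1).
\]
Since $|a_r|\le2\sqrt r<r+1$, the absolute value of this is $\gg\mathcal L$.

Third, we show that the terms $w(\sigma)S_0(\sigma)$ with $\sigma\notin G_0$
sum to $o(\mathcal L)$. By lemma~\ref{lm:line} it suffices to prove that
\begin{equation}\label{eq:small}
 \sum_{\sigma\notin G_0}|w(\sigma)|A_\sigma^{-1/2+\varepsilon}=o(1).
\end{equation}
By \eqref{eq:l1}, the terms with $A_\sigma>\mathcal L^{7/4}$ contribute
$\ll\mathcal L^{4/5-7/8+2\varepsilon}$. Suppose now that
$A_\sigma\le\mathcal L^{7/4}$. By lemma~\ref{lm:order}, $\sigma$ has order
$\gg\mathcal L/\log\mathcal L$. Thus $\chi(\sigma)$ has order
$\gg\mathcal L/(k\log\mathcal L)$, and
$w(\sigma)\ll\mathcal L^{-19/20+\varepsilon}$. By \eqref{eq:few} and partial
summation, these terms contribute
$\ll\mathcal L^{-19/20+7/8+3\varepsilon}$. Both exponents are negative for
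small $\varepsilon$, which proves \eqref{eq:small}.

It follows that $L'(\frac12,\chi^j)\ne0$ for some $j$ prime to $m$, and then
$P_{\chi^j}\ne0$ by \eqref{eq:gz}. The elements $P_\chi$ and $P_{\chi^j}$ of
$E(H_q)\otimes\overline\Q$ are conjugate under an automorphism of the second
factor. Hence $P_\chi\ne0$.
\end{proof}

\begin{proof}[End of the proof of thm.~\ref{thm:heegner}]
Suppose that $q$ is large and that $t(q-\eta(q))\le1.08\log\mathcal L$. As
$1.08\log2<\frac34$, we have $2^{t(m)}\le\mathcal L^{3/4}$ for every divisor
$m$ of $\#G$. By prop.~\ref{prop:criterion}, it remains to count the characters
whose kernel has order $k>\mathcal L^{1/20}$.

The group $G$ has a cyclic subgroup of index $h$, so it has at most $hm$
characters of order $m$. Taking $m=\#G/k$, we see that the proportion of
characters in question is at most
\[
 h\sum_{\substack{k\mid\#G\\k>\mathcal L^{1/20}}}\frac1k
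 \le h\,\mathcal L^{-1/40}\prod_{r\mid\#G}(1-r^{-1/2})^{-1}
 \le\mathcal L^{-1/40}\exp\big(O(\sqrt{\log\mathcal L})\big).
\]
The last step uses that the product has $O(\log\mathcal L)$ factors. The
right-hand side is $O(\mathcal L^{-1/50})$, which proves (ii).

By theorems of Erd\H os \cite{Erd} and Halberstam \cite{Hal}, both $t(p-1)$ and
$t(p+1)$ have normal order $\log\log p$. The hypothesis of (ii) therefore holds
for a set of primes of density one. Since $p\nmid\#G_p$ for $p>h$, the final
assertion of the theorem follows from (i) and (ii) with $\ell=q=p$.
\end{proof}

\end{document}
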